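\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{corollary}{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}

\title{\bf Completeness and stability of quasideterminant solutions of the Heisenberg magnet on Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the generalized Heisenberg magnet on an arbitrary Hermitian symmetric space of compact type, the two exceptional spaces included. A single quasideterminant gives globally regular multi-solitons with poles of any order. We show that these are exactly the fields which saturate a sharp lower bound for the energy in terms of finitely many eigenvalues. We then prove that all of them are orbitally stable in $H^1$. The estimate is linear in the perturbation, holds for all time, and remains uniform when eigenvalues collide. The proof also gives $L^2$ stability of the multi-solitons of the focusing vector, matrix and Fordy--Kulish nonlinear Schr\"odinger systems.
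\end{abstract}

\section{Introduction}

The continuous Heisenberg magnet is solvable by inverse scattering \cite{Tak,FT} and is gauge equivalent to the nonlinear Schr\"odinger (NLS) equation \cite{ZT}. Both equations have versions on every Hermitian symmetric space \cite{FK}. Saleem and Hassan \cite{SH} iterated a Darboux transformation of the generalized Heisenberg magnet (GHM) for $GL(n)$ and $SU(n)$, wrote the result in quasideterminants, and proposed Hermitian symmetric spaces as the next case. Solitons have also been built by dressing \cite{TU,Val} and from matrix spectral parameters \cite{Sak,DLS}.

Less is known about the stability of such solutions. For the scalar NLS equation, Mizumachi and Pelinovsky \cite{MP} proved $L^2$ stability of one soliton by removing it with a B\"acklund transformation. Koch and Tataru \cite{KT} proved uniform stability of all multi-solitons, with multiple eigenvalues allowed, in $H^s$ for $s>-\frac12$. For coupled systems the strongest orbital result known to us is that of Ling and Su \cite{LS}, which extends \cite{LPS}. It treats two components, $N$ distinct eigenvalues and perturbations small in $H^N$. Asymptotic stability for that system is studied by the $\bar\partial$ method in \cite{HLS}. For the easy-plane magnet, well separated chains of solitons are stable \cite{LG}.

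In this paper we construct the multi-solitons on every compact Hermitian symmetric space (Theorem \ref{T1}) and characterize them among all $H^1$ fields (Theorem \ref{T2}). Our main result is their uniform stability in $H^1$ (Theorem \ref{T3}). We know of no earlier result of this kind for the isotropic magnet, even for $SU(2)$. For the NLS systems we obtain stability in $L^2$, with a linear bound, for any number of components and any multiplicities.

The shape of our solution formula comes from \cite{Sak}, and the use of a trace formula as a Lyapunov functional comes from \cite{KT,KV}. The new step is a gradient inequality for this functional (Proposition \ref{grad}), which follows from the symmetries of the Darboux transformation. It makes any analysis of the soliton manifold or of a second variation unnecessary.

Let $\g\subset\mathfrak{su}(n)$ be a compact semisimple Lie algebra acting irreducibly on $\mathbb C^n$, with connected group $G$. Let $0\ne T\in\g$ satisfy $(\ad T)^3=-\ad T$. The orbit $M=\{g^{-1}Tg:g\in G\}$ is a Hermitian symmetric space of compact type, and every such space arises in this way. The GHM model for $U(x,t)\in M$ is
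\begin{equation}\label{ghm}
U_t=[U,U_{xx}].
\end{equation}
Since $[U,[U,U_x]]=-U_x$, it is the compatibility condition of
\begin{equation}\label{lax}
\Psi_x=zU\Psi,\qquad \Psi_t=\mathcal V\Psi,\qquad \mathcal V=-z^2U+z[U,U_x].
\end{equation}
This is the Lax pair of \cite{SH} with $z=(1-\lambda)^{-1}$ and $c^2=-1$.

We take $J=iT=\mathrm{diag}(j_1,\dots,j_n)$ with $j_1\ge\dots\ge j_n$. By irreducibility, consecutive distinct eigenvalues of $J$ differ by $1$. Blocks always refer to the eigenspaces of $J$, and $X^\perp$ is the block off-diagonal part of $X$. On $\m=\{X\in\g:X=X^\perp\}$ the map $\ad T$ is an isometry with square $-1$. We put $|X|^2=\Tr X^\dagger X$, so that $|X^\perp|$ and $|[T,X]|$ are comparable. The phase space is
\[
\cX=\{U:\mathbb R\to M\ :\ U-T\in H^1\}.
\]
We also use the Banach algebra $\cA$ of continuous matrix functions of $x$ which have limits at $\pm\infty$ and finite norm
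\[
\|X\|_\cA=\|X\|_\infty+\|[T,X]\|_2 .
\]

The symbol $\oint$ includes the factor $1/2\pi i$. The set $\Omega=\Omega_1\cup\dots\cup\Omega_l$ is always a union of open discs whose closures are disjoint and lie in the upper half-plane $\mathbb C^+$. Its boundary is $\Gamma=\Gamma_1\cup\dots\cup\Gamma_l$. The quasideterminant \cite{GR} which we need is
\[
\begin{vmatrix}X_{11}&X_{12}\\ X_{21}&\boxed{X_{22}}\end{vmatrix}=X_{22}-X_{21}X_{11}^{-1}X_{12}.
\]

\section{Darboux transformation}

In this section we construct a Darboux transformation which removes a whole group of eigenvalues from an arbitrary field. We estimate it without reference to the distances between those eigenvalues.

We first change gauge. A \emph{frame} of $U\in\cX$ is a unitary matrix function $g$ with
\begin{equation}
U=g^{-1}Tg,\qquad g_x=Qg,\qquad Q=Q^\perp,\qquad g(-\infty)=I .
\end{equation}
We call $Q$ the \emph{potential} of $U$.

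\begin{lemma}\label{frame}
Every $U\in\cX$ has a unique frame. It is $G$-valued and lies in $\cA$, and $Q\in L^2(\mathbb R;\m)$ with $|Q|=|U_x|$. For $U,V$ in a bounded subset of $\cX$,
\begin{equation}\label{equiv}
\|U-V\|_{H^1}\lesssim\|g_U-g_V\|_\cA+\|Q_U-Q_V\|_2 ,
\end{equation}
and the reverse estimate holds when $\|U-V\|_{H^1}$ is small.
\end{lemma}

\begin{proof}
Solve $g_x=-g[U,U_x]$ with $g(0)\in G$ and $g(0)U(0)g(0)^{-1}=T$. Then $gUg^{-1}$ is constant, and
\begin{equation}\label{gauge}
Q=-g[U,U_x]g^{-1}\in\m,\qquad U_x=g^{-1}[T,Q]g,\qquad U-T=g^{-1}[T,g].
\end{equation}
Suppose that $V$ has a frame $g_V$. Where $g_VUg_V^{-1}$ is near $T$, write it as $e^{-\zeta}Te^{\zeta}$ with $\zeta\in\m$ small. Then $g=ke^\zeta g_V$ with $k$ unitary and block diagonal. The diagonal blocks of $g_xg^{-1}$ vanish, so
\begin{equation}\label{kx}
|k_x|\lesssim|\zeta|\,(|\zeta_x|+|Q_V|).
\end{equation}
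Taking $V=T$ and $|x|$ large, we find that $g$ has block diagonal limits at $\pm\infty$. We may therefore normalize $g(-\infty)=I$. Two frames differ by a block diagonal left factor with zero derivative, so they coincide.

Estimate (\ref{equiv}) follows from (\ref{gauge}). If $\varepsilon=\|U-V\|_{H^1}$ is small, then $\zeta$ is defined on the whole line and $\|\zeta\|_{H^1}\lesssim\varepsilon$. Now (\ref{kx}) gives $\|g_U-g_V\|_\infty\lesssim\varepsilon$, and (\ref{gauge}) gives the remaining terms.
\end{proof}

The function $\psi=g\Psi$ satisfies $\psi_x=(zT+Q)\psi$. With $\psi=me^{zxT}$ this becomes
\begin{equation}\label{meq}
m_x=z[T,m]+Qm .
\end{equation}
Two elementary principles will be used repeatedly.
\begin{itemize}
\item[(P1)] If $\im z>0$, a solution of $X_x=z[T,X]$ which is bounded on $\mathbb R$ is constant and commutes with $T$. The same holds with $\ad T$ in place of $T$.
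\item[(P2)] By reflection, a meromorphic matrix function on $\mathbb C$ with no poles in $\im z\ge0$ is entire if it is Hermitian or anti-Hermitian on $\mathbb R$. It is also entire if it is unitary on $\mathbb R$ and invertible in $\mathbb C^+$.
\end{itemize}
Let $\pi$ be the orthogonal projection of $\mathfrak{gl}(n,\mathbb C)$ onto $\g^{\mathbb C}$. It commutes with $\ad X$ for $X\in\g^{\mathbb C}$. For a block diagonal matrix $\Delta$, let $\nu(\Delta)$ be the product of its leading $d\times d$ minors over all $d$ with $j_d>j_{d+1}$. Along any family with $\det\Delta=1$,
\begin{equation}\label{nu}
\dot\nu/\nu=\Tr(J\Delta^{-1}\dot\Delta).
\end{equation}
The next lemma adapts the exterior power construction of Beals and Coifman \cite{BC} to $L^2$ potentials.

\begin{lemma}\label{jost}
Let $Q\in L^2(\mathbb R;\m)$. There is a holomorphic function $\alpha$ on $\mathbb C^+$ with the following properties.
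\begin{enumerate}
\item[(a)] If $\alpha(z)\neq0$, then (\ref{meq}) has a unique bounded solution with $m(-\infty)=I$. It satisfies $\det m=1$ and $\alpha=\nu(m(+\infty))$, and $\Ad m$ commutes with $\pi$.
\item[(b)] The product $\alpha m$ extends to a smooth $\cA$-valued function of $(Q,z)\in L^2\times\mathbb C^+$, holomorphic in $z$. It is bounded, together with its first derivatives, for $\|Q\|_2$ bounded and $z$ in a compact set. Moreover $\alpha\to1$ as $\im z\to\infty$, uniformly for $\|Q\|_2$ bounded.
\item[(c)] With $R=mTm^{-1}\in\g^{\mathbb C}$, every variation of $(Q,z)$ satisfies
\begin{equation}\label{var}
\dot\alpha/\alpha=i\int\Tr\big((R-T)(\dot zT+\dot Q)\big)\,dx .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ and $Q$ act on an exterior power of $\mathbb C^n$. Let $s$ be the largest eigenvalue of $J$ there, let $\Pi$ be its eigenprojection, and put $\kappa=\im z$. Then $\Pi Q\Pi=0$, and $s-J\ge1$ on $\ker\Pi$. For $e=\Pi e$, the bounded solutions of $f_x=iz(s-J)f+Qf$ with $f(-\infty)=e$ are the bounded solutions of
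\[
\Pi f=e+\int_{-\infty}^x\Pi Q(1-\Pi)f\,dy,\qquad
(1-\Pi)f=\int_{-\infty}^xe^{iz(s-J)(x-y)}(1-\Pi)Qf\,dy .
\]
Use the norm $\|f\|_\infty+\kappa^{1/2}\|(1-\Pi)f\|_2$. By the Cauchy--Schwarz and Young inequalities, the integral operator has norm $O(\kappa^{-1/2}\|Q\|_2)$. Cut the line into $O(1+\|Q\|_2^2/\kappa)$ intervals on each of which $\kappa^{-1/2}\|Q\|_2$ is small. The operator is triangular for this decomposition, with diagonal parts of norm at most $\frac12$. The system is therefore uniquely solvable, with a bound depending only on $\|Q\|_2^2/\kappa$. The operator is linear in $Q$ and holomorphic in $z$, so $f$ has the regularity and bounds stated in (b). Also $\Pi f$ has limits at $\pm\infty$, and $(1-\Pi)f$ tends to zero there. The adjoint equation is solved from $+\infty$ in the same way.

Let $j_d>j_{d+1}$, and let $e_k$ be a basis vector in the block which follows position $d$. Let $f_d$ and $f_{d,k}$ be the solutions with limits $e_1\wedge\dots\wedge e_d$ and $e_1\wedge\dots\wedge e_d\wedge e_k$ at $-\infty$. Let $h_d$ be the adjoint solution with limit $e_1^*\wedge\dots\wedge e_d^*$ at $+\infty$. The pairing $a_d=\langle h_d,f_d\rangle$ is independent of $x$ and tends to $1$ as $\kappa\to\infty$. For the first block we use $d=0$ and $h_0=a_0=1$.

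Contraction is $GL(n)$-equivariant. Hence the contraction of $f_{d,k}$ with $h_d$ solves the $k$th column of (\ref{meq}). It tends to $a_de_k$ at $-\infty$, and its components outside the block of $e_k$ lie in $L^2$. Divide it by $a_d$ to get the $k$th column of $m$, and put $\alpha=\prod_da_d$. This proves (b).

The determinant of $m$ is constant in $x$, so it equals $1$, and uniqueness follows from (P1). The wedge product of the first $d$ columns is $f_d$, so $a_d$ is the leading $d\times d$ minor of $m(+\infty)$. By (P1), $(\Ad m)^{-1}\pi\Ad m=\pi$. This proves (a).

Finally, $W=m^{-1}\dot m$ satisfies
\[
W_x=z[T,W]+m^{-1}\big(\dot z[T,m]+\dot Qm\big),\qquad W(-\infty)=0 .
\]
Integrating $\Tr(JW)_x$ and using (\ref{nu}) gives (c).
\end{proof}

The zeros of $\alpha$, counted with multiplicity, are the \emph{eigenvalues} of $Q$ or $U$. For a Grassmannian in its defining representation, $\alpha$ is the determinant of the inverse transmission matrix. Since $R-T=-[T,m]m^{-1}$ and $[T,m]$ is off-diagonal, we have
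\begin{equation}\label{pair}
\int|\Tr(X(R-T))|\,dx\le\|[T,m]\|_2\,\|m^{-1}X\|_\cA\qquad(X\in\cA).
\end{equation}

Next we describe the Darboux matrices. A rational matrix $B(z)$ is \emph{inner} if it has no poles in $\im z\ge0$, is unitary on $\mathbb R$, and satisfies $B(\infty)=I$. A \emph{spectral pair} consists of a $K\times K$ matrix $A$ with spectrum in $\mathbb C^+$ and an $n\times K$ matrix $\Theta$, such that the columns of $\Theta(z-A)^{-1}$ are linearly independent functions of $z$. For such a pair,
\begin{equation}\label{lyap}
S=\int_0^\infty e^{-isA^\dagger}\Theta^\dagger\Theta e^{isA}\,ds>0,\qquad SA-A^\dagger S=i\Theta^\dagger\Theta .
\end{equation}
We put
\begin{equation}\label{B}
B(z)=\begin{vmatrix}(z-A^\dagger)S&\Theta^\dagger\\ i\Theta&\boxed{I}\end{vmatrix}
=I-i\Theta S^{-1}(z-A^\dagger)^{-1}\Theta^\dagger .
\end{equation}
From $i\Theta^\dagger\Theta=(z-A^\dagger)S-S(z-A)$ we obtain
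\begin{gather}
B(z)\Theta(z-A)^{-1}=\Theta S^{-1}(z-A^\dagger)^{-1}S,\qquad
\det B=\frac{\det(z-A)}{\det(z-A^\dagger)},\label{B1}\\
B(z)^{-1}=B(\bar z)^\dagger=I+i\Theta(z-A)^{-1}S^{-1}\Theta^\dagger .\label{B2}
\end{gather}
Thus $B$ is inner.

Let $\cH$ be the space of matrix functions holomorphic in $\Omega$ and continuous up to $\Gamma$, with the supremum norm. The following factorization is classical \cite{BGR}. We prove it by contour integrals, as in \cite{Beyn}, because we need smoothness at multiple zeros.

\begin{lemma}\label{fact}
Let $F\in\cH$ with $\det F\ne0$ on $\Gamma$. There is a unique inner $B$, invertible in $\mathbb C^+\setminus\Omega$, such that $FB^{-1}$ is holomorphic and invertible in $\Omega$. It has the form (\ref{B}), with a spectral pair which can be chosen locally as a smooth function of $F$. By transposition, there is likewise a unique smooth left inner factor.
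\end{lemma}

\begin{proof}
Let $\det F$ have $K$ zeros in $\Omega$. By the local Smith form, the polar parts of $F^{-1}y$, with $y$ a holomorphic vector, form a space of dimension $K$. Choose a polynomial matrix $Y$ such that the columns of the polar part $\mathcal P$ of $F^{-1}Y$ are a basis of this space. Choose a polynomial matrix $X$ such that $H=\oint_\Gamma XF^{-1}Y\,dz$ is invertible.

The space is preserved by multiplying by $z$ and taking the polar part. Hence $z\mathcal P-\Theta=\mathcal PA$, where
\[
\Theta=\oint_\Gamma F^{-1}Y\,dz,\qquad A=H^{-1}\oint_\Gamma zXF^{-1}Y\,dz .
\]
Thus $\mathcal P=\Theta(z-A)^{-1}$. Every eigenvalue of $A$ is a pole of $\mathcal P$, so $(A,\Theta)$ is a spectral pair with spectrum in $\Omega$. Since $F\mathcal P$ is holomorphic, so is $FB^{-1}$ by (\ref{B2}). Its determinant has no zeros, by (\ref{B1}).

For nearby $F$ the number $K$ is unchanged and $H$ stays invertible. The same $X$ and $Y$ can then be used, which gives smoothness. The quotient of two factors equals $I$ by (P2) and Liouville's theorem.
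\end{proof}

Taking $F$ inner shows that every inner matrix has the form (\ref{B}). By uniqueness, the factorization commutes with conjugation by $e^{sT}$. Block diagonal $F$ therefore have block diagonal factors.

Let $D=I+D_1/z+\cdots$ be rational and unitary on $\mathbb R$. We call $D$ \emph{admissible} if $D(z)\g D(z)^{-1}=\g$ for real $z$, or equivalently if $\Ad D$ commutes with $\pi$. For $\g=\mathfrak{su}(n)$ this is no restriction. Admissibility implies $[T,D_1]\in\m$. It also implies that $\Ad D(0)$ preserves $M$, since the real axis joins $\Ad D(0)$ to the identity through automorphisms of $\g$.

Suppose now that $D$ depends on $x$ and intertwines two $\m$-valued potentials:
\begin{equation}\label{darb}
D_x=(zT+Q)D-D(zT+Q^0).
\end{equation}
The terms of order $1$ and $z^{-1}$ are
\begin{equation}\label{Q0}
Q^0=Q+[T,D_1],\qquad \partial_xD_1=[T,D_2]+QD_1-D_1Q^0 .
\end{equation}
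Here $D_1$ is anti-Hermitian. Multiplying the second equation by $T$ and taking the real part of the trace gives $\partial_x\Tr(TD_1)=-\frac12\Tr((Q+Q^0)[T,D_1])$, that is,
\begin{equation}\label{loc1}
|Q|^2-|Q^0|^2=-2\,\partial_x\Tr(TD_1).
\end{equation}
Let $g$ be unitary with $g_x=Qg$. Put $g^0=D(x;0)^{-1}g$, $U=g^{-1}Tg$ and $U^0=(g^0)^{-1}Tg^0$, so that $g^0_x=Q^0g^0$. The matrix $Z=D_zD^{-1}$ obeys $Z_x=[zT+Q,Z]+T-DTD^{-1}$. At $z=0$ this reads $(g^{-1}Zg)_x=U-U^0$, and therefore
\begin{equation}\label{loc2}
|U-T|^2-|U^0-T|^2=2\,\partial_x\Tr\big(Tg^{-1}Z(x;0)g\big).
\end{equation}

We can now remove eigenvalues. Fix $\Omega$ and $E,\gamma>0$, and let
\[
\cO=\{Q\in L^2(\mathbb R;\m):\ \|Q\|_2<E,\ \ |\alpha|>\gamma\text{ on }\Gamma\}.
\]
For $Q\in\cO$ let $z_1,\dots,z_N$ be the eigenvalues in $\Omega$. Let $\widehat B(x;\cdot)$ be the left inner factor of $\alpha m(x;\cdot)$. Our Darboux matrix is
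\begin{equation}\label{rem}
D=\widehat B/b,\qquad b(z)=\prod_{k=1}^N\frac{z-z_k}{z-\bar z_k}.
\end{equation}
Then $m=Dm^0$ with $m^0$ holomorphic and invertible in $\Omega$, and $\det D=1$.

\begin{proposition}\label{removal}
The matrix (\ref{rem}) is admissible, tends to $I$ as $x\to-\infty$, and satisfies (\ref{darb}) with $Q^0\in L^2(\mathbb R;\m)$. There is a constant $L$, depending only on $\g,T,\Omega,E,\gamma$, such that $\|D(\cdot;0)\|_\cA\le L$ and, for every variation $\dot Q$,
\begin{equation}\label{lip}
\|\dot Q^0\|_2+\|\dot D(\cdot;0)\|_\cA\le L\|\dot Q\|_2 .
\end{equation}
Furthermore
\begin{equation}\label{tr1}
\|Q\|_2^2=\|Q^0\|_2^2+4\sum_k\im z_k .
\end{equation}
If $Q$ is the potential of $U\in\cX$, then $U^0\in\cX$ has frame $g^0$, and
\begin{equation}\label{tr2}
\|U-T\|_2^2=\|U^0-T\|_2^2+4\sum_k\frac{\im z_k}{|z_k|^2}.
\end{equation}
\end{proposition}

The variations in (\ref{lip}) are taken at each fixed $x$. By Minkowski's inequality they integrate to Lipschitz bounds along segments in $\cO$.

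\begin{proof}
The curve $x\mapsto F(x)=\alpha m(x;\cdot)$ is locally absolutely continuous in $\cH$. By Vitali's theorem it converges in $\cH$ as $x\to\pm\infty$. Hence $D$ tends to $I$ at $-\infty$ and to a block diagonal matrix $D^+$ at $+\infty$. For almost every $x$,
\[
D^{-1}(zT+Q)D-D^{-1}D_x=(m^0_x+zm^0T)(m^0)^{-1}.
\]
The left side is rational and anti-Hermitian on $\mathbb R$, and the right side is holomorphic in $\Omega$. By (P2) it is a polynomial, namely $zT+Q+[T,D_1]$. This is (\ref{darb}). In the same way,
$(\Ad D)^{-1}\pi\Ad D=(\Ad m^0)\pi(\Ad m^0)^{-1}$
is a polynomial with value $\pi$ at infinity. So $D$ is admissible and $Q^0\in\m$.

By Lemma \ref{jost}(b) and Montel's theorem, all the functions $F(x)$, for $Q\in\cO$ and $x\in\mathbb R$, lie in one compact subset of $\cH$. On this set $|\det F|\ge\gamma^n$ on $\Gamma$. By Lemma \ref{fact}, the coefficient $\widehat B_1$ and the value $\widehat B(0)$ are bounded in $C^2$, as functions of $F$, on a fixed neighbourhood of the set. Let $\varphi(F)$ be $[T,\widehat B_1]$ or $[T,\widehat B(0)]$. It vanishes on block diagonal $F$, so
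\[
|\varphi(F)|\lesssim\|F^\perp\|_\cH,\qquad
|d\varphi(F)\dot F|\lesssim\|\dot F^\perp\|_\cH+\|F^\perp\|_\cH\|\dot F\|_\cH .
\]
Indeed, for small $F^\perp$ we compare with the point $F-F^\perp$, and otherwise the $C^1$ bound suffices.

Cauchy's formula on slightly larger circles and Lemma \ref{jost}(b) show that $\|F^\perp(x)\|_\cH$ is bounded in $L^2(dx)$. They also bound $\|\dot F^\perp(x)\|_\cH$ in $L^2(dx)$, and $\|\dot F(x)\|_\cH$ in $L^\infty(dx)$, by a multiple of $\|\dot Q\|_2$. The scalar $b$ is the inner factor of $\alpha$ and is controlled in the same way. This proves the bounds, and $Q^0\in L^2$.

The rational function $\nu(D^+)$ is unimodular on $\mathbb R$ and equals $1$ at infinity. Its divisor in $\mathbb C^+$ is that of $\alpha|_\Omega$. So $\nu(D^+)=b$, and (\ref{nu}) gives $i\Tr(TD^+_z(D^+)^{-1})=b'/b$. At $z=\infty$ and $z=0$ we find
\[
\Tr(TD_1^+)=-2\sum_k\im z_k,\qquad \Tr\big(TZ(+\infty;0)\big)=2\sum_k\frac{\im z_k}{|z_k|^2}.
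\]
Since $g(+\infty)$ commutes with $T$, integration of (\ref{loc1}) and (\ref{loc2}) gives (\ref{tr1}) and (\ref{tr2}).
\end{proof}

\section{Quasideterminant solutions}

We now dress the vacuum $U=T$, whose wave function is $\Psi_0=e^{(zx-z^2t)T}$. Take a spectral pair $(A,\Theta_0)$ whose inner matrix $B_{\rm in}$ is admissible. The matrix $A$ may have any Jordan form. With $\Pi_j$ the eigenprojections of $J$, put
\begin{equation}\label{theta}
\Theta(x,t)=\sum_j\Pi_j\Theta_0\,e^{-ij(xA-tA^2)} .
\end{equation}
Define $S$ and $B(x,t;z)$ by (\ref{lyap}) and (\ref{B}), and set
\begin{equation}\label{sol}
U=\begin{vmatrix}-A^\dagger S&\Theta^\dagger\\ i\Theta&\boxed{I}\end{vmatrix}^{-1}T\,
\begin{vmatrix}-A^\dagger S&\Theta^\dagger\\ i\Theta&\boxed{I}\end{vmatrix}.
\end{equation}
A \emph{multi-soliton} is a field of this form at a fixed time. The vacuum is the case $K=0$. Products of factors built from Hermitian projectors are inner up to normalization, so the unitary $N$-fold dressings of the vacuum in \cite{SH} are included.

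\begin{theorem}\label{T1}
Formula (\ref{sol}) is a smooth $M$-valued solution of (\ref{ghm}) on $\mathbb R^2$, and $U(\cdot,t)\in\cX$. Its function $\alpha$ is a finite Blaschke product whose zeros lie in the spectrum of $A$. Removing all its eigenvalues gives $Q^0=0$.
\end{theorem}

\begin{proof}
Inspection of each block row shows that
\begin{equation}\label{entire}
\Theta(z-A)^{-1}-\Psi_0\Theta_0(z-A)^{-1}\quad\text{is entire in }z .
\end{equation}
If $\Theta(z-A)^{-1}v\equiv0$, then $\Theta_0(z-A)^{-1}v$ is entire and vanishes at infinity, so $v=0$. Thus $(A,\Theta)$ is a spectral pair, and $S>0$ for all $(x,t)$.

Put $\psi=B\Psi_0B_{\rm in}^{-1}$. By (\ref{B1}), (\ref{B2}) and (\ref{entire}), $\psi^{-1}$ is holomorphic in $\mathbb C^+$ and has determinant $1$. By (P2), $\psi^{\pm1}$ are entire. The rational function
$(\Ad B)\pi(\Ad B)^{-1}=(\Ad\psi)\pi(\Ad\psi)^{-1}$
is then constant, so $B$ is admissible.

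The logarithmic derivatives of $\psi$ are also rational and entire. Expansion at infinity gives
\begin{equation}\label{nlslax}
\psi_x\psi^{-1}=zT+Q,\qquad \psi_t\psi^{-1}=-z^2T-zQ+Q_2 ,
\end{equation}
where $Q=[B_1,T]\in\m$ and $Q_2$ is independent of $z$. Let $g=B(x,t;0)$. Then $g_x=Qg$, $g_t=Q_2g$, $U=g^{-1}Tg\in M$ and $g^{-1}Qg=-[U,U_x]$. Hence $\Psi=g^{-1}\psi$ solves (\ref{lax}), and $U$ solves (\ref{ghm}).

The matrices $B(x,t;\cdot)$ have the fixed denominator $\det(z-A^\dagger)$ and are unitary on $\mathbb R$. Their numerators therefore lie in a compact set of polynomials. They satisfy (\ref{darb}) with $Q^0=0$. By (\ref{loc1}) and (\ref{loc2}), the functions $|Q|^2$ and $|U-T|^2$ have bounded primitives. So $U(\cdot,t)\in\cX$.

Let $m$ be the solution of Lemma \ref{jost} for this $Q$. By (P1), $B=mB^-$ with $B^-=\lim_{x\to-\infty}B$ block diagonal. By compactness, the limits of $B$ at both ends are inner. Hence $m$ and $m(+\infty)$ are rational, unitary on $\mathbb R$, and equal to $I$ at infinity. They are holomorphic and invertible in $\mathbb C^+$ away from the spectrum of $A$. This proves the claim about $\alpha$.

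It follows that $\alpha m$ is inner. If $\Omega$ contains all the eigenvalues, then $D=m$ and $Q^0=0$. The frame of $U$ is $k^{-1}g$ with $k=B^-(0)$. Passing to it only conjugates $Q$ and $m$ by $k$, which does not affect these conclusions.
\end{proof}

Differentiation of (\ref{lyap}) gives $S_x=\Theta^\dagger J\Theta$, so $\Tr(TB_1)=-\partial_x\log\det S$. By (\ref{loc1}) the energy density is
\begin{equation}\label{tau}
|U_x|^2=2\,\partial_x^2\log\det S .
\end{equation}

We next show that formula (\ref{sol}) is complete. For $SU(2)$ and rapidly decaying fields, the two inequalities below follow from the classical trace identities \cite{FT}.

\begin{theorem}\label{T2}
Let $U\in\cX$, and let $z_1,\dots,z_N$ be finitely many of its eigenvalues, each listed with its full multiplicity. Then
\[
\|U_x\|_2^2\ge4\sum_k\im z_k,\qquad \|U-T\|_2^2\ge4\sum_k\frac{\im z_k}{|z_k|^2}.
\]
Equality holds in either one if and only if $U$ is a multi-soliton and the list contains all its eigenvalues. Moreover, every $Q\in\cO$ with $Q^0=0$ is the potential of a multi-soliton with frame $D(\cdot;0)$.
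\end{theorem}

\begin{proof}
Surround the $z_k$ by small discs and apply (\ref{tr1}) and (\ref{tr2}). This gives the inequalities. Equality in either one is equivalent to $Q^0=0$, because $g^0(-\infty)=I$. By Theorem \ref{T1}, it holds for a multi-soliton with its full list of eigenvalues. It then fails for any shorter list.

It remains to prove the last assertion. Let $Q^0=0$. By (\ref{darb}),
\[
\psi=\widehat B(x;z)\,e^{zxT}\,\widehat B(0;z)^{-1}
\]
solves $\psi_x=(zT+Q)\psi$ with $\psi=I$ at $x=0$. It is therefore entire and invertible. So $\widehat B(x;\cdot)$ is the right inner factor of $\widehat B(0;z)e^{-zxT}$.

Choose a spectral pair for the admissible inner matrix $B_{\rm in}=\widehat B(0;\cdot)$. The proof of Theorem \ref{T1} shows that $B(x,0;\cdot)$ is the right inner factor of the same function. The two factors coincide by Lemma \ref{fact}. Hence $D(x;0)^{-1}TD(x;0)$ is the field (\ref{sol}) at $t=0$. By (\ref{darb}) its frame is $D(\cdot;0)$ and its potential is $Q$.
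\end{proof}

\section{Stability of the quasideterminant solutions}

We consider solutions of (\ref{ghm}) with $U-T\in C(\mathbb R;H^2)$. One exists for every $M$-valued initial field with $U-T\in H^2$ \cite{RRS}. No constant below depends on the $H^2$ norm.

\begin{theorem}\label{T3}
Fix $\g$, $T$, $\Omega$, a compact set $\mathcal K\subset\Omega$ and an integer $N$. There are $\varepsilon_0,C>0$ with the following property. Let $V$ be any multi-soliton with $N$ eigenvalues, all in $\mathcal K$, and let $U$ be a solution with
\[
\varepsilon=\|U(0)-V\|_{H^1}\le\varepsilon_0 .
\]
Then for every $t\in\mathbb R$ there is a multi-soliton $V^t$ such that
\begin{equation}
\|U(t)-V^t\|_{H^1}\le C\varepsilon .
\end{equation}
All eigenvalues of $V^t$ lie in $\Omega$. In each disc $\Omega_j$ they have the same number and the same sum as those of $V$.
\end{theorem}

Every compact subset of $\mathbb C^+$ lies in a single disc of the allowed kind. The estimate is thus uniform in the positions, phases and polarizations of the solitons, and through collisions of eigenvalues. If the eigenvalues of $V$ are simple, we may instead give each its own disc. Then $V^t$ has exactly the eigenvalues of $V$.

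We first identify the conserved quantities.

\begin{lemma}\label{cons}
The quantities $\|U_x\|_2$, $\|U-T\|_2$ and $\alpha(z)$ are independent of $t$.
\end{lemma}

\begin{proof}
The first two statements follow on pairing $U_t=[U,U_x]_x$ with $U_{xx}$ and with $U-T$.

For the third, restrict $t$ to a compact interval, and take $\im z$ so large that $m^{\pm1}$ are uniformly bounded. The transition matrix of $\Psi_x=zU\Psi$ is
\[
\mathcal T(x,y)=g(x)^{-1}m(x)\,e^{z(x-y)T}\,m(y)^{-1}g(y).
\]
Duhamel's formula and $zU_t=\mathcal V_x-[zU,\mathcal V]$ give $\mathcal T_t=\mathcal V(x)\mathcal T-\mathcal T\mathcal V(y)$.

Pass to the $d$th exterior power, where $j_d>j_{d+1}$, and use the notation of the proof of Lemma \ref{jost}. As $x\to\infty$ and $y\to-\infty$, the matrix $e^{izs(x-y)}\mathcal T$ converges boundedly to $\chi_da_d\Pi$. Here $\chi_d$ is the leading minor of $g(+\infty)^{-1}$, a unimodular number independent of $z$. At both ends $\mathcal V$ converges boundedly to $-z^2T$, which commutes with $\Pi$. Integrating in $t$ and taking the limit, we find that $\chi_da_d$ is constant in time. Letting $\im z\to\infty$ shows that $\chi_d$ is constant. So $a_d$ is constant for large $\im z$, and by analytic continuation on all of $\mathbb C^+$.
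\end{proof}

Let $\mathcal B\subset\cO$ be an open ball of $L^2(\mathbb R;\m)$. The number $N_j$ of eigenvalues in $\Omega_j$ is constant on $\mathcal B$. Their sum $\sigma_j=\oint_{\Gamma_j}z\,(\alpha'/\alpha)\,dz$ is a smooth function of $Q$. Fix complex numbers $\sigma_j^*$, with $\sigma_j^*=0$ if $N_j=0$, and define
\begin{equation}
\delta=\|Q\|_2^2-4\sum_j\im\sigma_j=\|Q^0\|_2^2,\qquad
\Phi=\delta+\sum_j|\sigma_j-\sigma_j^*|^2 .
\end{equation}
These smooth functionals depend only on $\|Q\|_2$ and $\alpha$. Gradients refer to the inner product $\langle X,Y\rangle=-\int\Tr(XY)\,dx$.

\begin{proposition}\label{grad}
There is a constant $C_1$, depending only on $\g,T,\Omega,E,\gamma$, such that
\begin{equation}\label{loj}
\Phi^{1/2}\le C_1\|\nabla\Phi\|_2\qquad\text{on }\mathcal B .
\end{equation}
If $\mathcal B$ has centre $Q$ and radius greater than $2C_1\Phi(Q)^{1/2}$, then there is $Q_*\in\mathcal B$ with
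\[
\Phi(Q_*)=0,\qquad \|Q-Q_*\|_2\le2C_1\Phi(Q)^{1/2}.
\]
\end{proposition}

The idea is that the Hamiltonian flows of the eigenvalues leave $Q^0$ fixed, while that of $\|Q\|_2^2$ rotates it. The flow of $\Phi$ therefore moves $Q^0$ with speed $2\|Q^0\|_2$. By (\ref{lip}), this is impossible unless $\nabla\Phi$ is at least comparable to $Q^0$.

\begin{proof}
\emph{Step 1: the gradient.}
Let $P_j(x;z)$ be the polar part of $R$ in $\Omega_j$, and let $r_j=\oint_{\Gamma_j}(R-T)\,dz$. For $c\in\mathbb C^l$ put
\[
Y_c(z)=\sum_j\big(c_jP_j(z)-\bar c_jP_j(\bar z)^\dagger\big),\qquad
\rho_c=\sum_j\big(c_jr_j-\bar c_jr_j^\dagger\big).
\]
The function $Y_c$ is rational, anti-Hermitian on $\mathbb R$, and equal to $\rho_c/z+O(z^{-2})$ at infinity. Away from its poles it lies in $\cA$ and vanishes at $x=\pm\infty$. Also $\rho_c\in L^2(\mathbb R;\g)$.

By (\ref{var}),
\[
\dot\sigma_j=-\oint_{\Gamma_j}\frac{\dot\alpha}{\alpha}\,dz=-i\int\Tr(r_j\dot Q)\,dx .
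\]
So $\rho_c^\perp$ is the gradient of $2\im\sum_jc_j\sigma_j$. With $\mathbf 1=(1,\dots,1)$ we obtain
\begin{equation}\label{gradphi}
\nabla\delta=2Q-2\rho_{\mathbf 1}^\perp,\qquad
\nabla\Phi=\nabla\delta+\rho_w^\perp,\qquad w_j=i\,\overline{(\sigma_j-\sigma_j^*)} .
\end{equation}

\emph{Step 2: two families of variations.}
Taking polar parts in $R_x=[zT+Q,R]$ gives $\partial_xP_j=[zT+Q,P_j]-[T,r_j]$. Therefore
\[
\partial_xY_c=[zT+Q,Y_c]-[T,\rho_c].
\]
Consider the variation $\dot Q=-[T,\rho_c]$. Both $\dot m$ and $Y_cm$ solve the linearization of (\ref{meq}), are bounded, and vanish at $-\infty$. By (P1),
\begin{equation}\label{mdot}
\dot m=Y_cm .
\end{equation}
Inserting $m=Dm^0$, we get
\[
D^{-1}(\dot D-Y_cD)=-\dot m^0(m^0)^{-1}.
\]
The left side is rational, is anti-Hermitian on $\mathbb R$, and vanishes at infinity. Its poles in $\mathbb C^+$ could lie only in $\Omega$, where the right side is holomorphic. By (P2) it is zero. Hence $\dot D_1=\rho_c$, and (\ref{Q0}) gives $\dot Q^0=0$.

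On the other hand, conjugating $Q$ by $e^{sT}$ conjugates $m$, $D$ and $Q^0$ in the same way. The linear map $\dot Q\mapsto\dot Q^0$ therefore acts by
\begin{equation}\label{key}
[T,\rho_c]\mapsto0,\qquad [T,Q]\mapsto[T,Q^0].
\end{equation}

\emph{Step 3: the bound for $\delta$.}
By (\ref{gradphi}) and (\ref{key}), this map sends $[T,\nabla\Phi]$ to $2[T,Q^0]$. Since $\ad T$ is an isometry of $\m$, (\ref{lip}) gives
\begin{equation}\label{s3}
2\|Q^0\|_2\le L\|\nabla\Phi\|_2 .
\end{equation}
Moreover $\delta^{1/2}=\|Q^0\|_2$ is $L$-Lipschitz on $\mathcal B$, so $\|\nabla\delta\|_2\le2L\|Q^0\|_2$. With (\ref{gradphi}) and (\ref{s3}) this yields
\begin{equation}\label{s3b}
\|\rho_w^\perp\|_2\le(1+L^2)\|\nabla\Phi\|_2 .
\end{equation}

\emph{Step 4: the bound for $w$.}
Because $\alpha'$ is bounded, $|\alpha|>\gamma/2$ on annuli of fixed width about $\Gamma$. On these annuli, (\ref{mdot}) and Lemma \ref{jost}(b) give $\|Y_w\|_\cA\lesssim\|\rho_w^\perp\|_2$. The polar part of $Y_w$ in $\Omega_j$ is $w_jP_j$. Cauchy's formula on the inner boundary of the annulus therefore gives
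\[
\|w_jP_j(\cdot;z)\|_\cA\lesssim\|\rho_w^\perp\|_2\qquad(z\in\Gamma_j).
\]
The function $\Tr(R-T-P_j)^2$ is holomorphic in $\Omega_j$. We also have $\Tr(R-T)^2=-2\Tr(T(R-T))$, and $\oint_{\Gamma_j}\Tr P_j^2\,dz=0$ because $P_j^2=O(z^{-2})$ at infinity. Together with (\ref{var}), these facts give
\[
N_j=i\int\!\oint_{\Gamma_j}\Tr\big(T(R-T)\big)\,dz\,dx
=-i\int\!\oint_{\Gamma_j}\Tr\big(P_j(R-T)\big)\,dz\,dx .
\]
By (\ref{pair}), $N_j|w_j|\lesssim\|\rho_w^\perp\|_2$. If $N_j=0$, then $w_j=0$. Since $\Phi=\|Q^0\|_2^2+\sum_j|w_j|^2$, estimates (\ref{s3}) and (\ref{s3b}) now prove (\ref{loj}).

\emph{Step 5: descent.}
We use the argument of \L ojasiewicz \cite{Loj}. Solve $dQ/ds=-\nabla\Phi$, starting at the centre of $\mathcal B$. While $\Phi>0$,
\[
\frac{d}{ds}\Phi^{1/2}=-\frac{\|\nabla\Phi\|_2^2}{2\Phi^{1/2}}\le-\frac1{2C_1}\Big\|\frac{dQ}{ds}\Big\|_2 .
\]
The trajectory thus has length at most $2C_1\Phi(Q)^{1/2}$. It stays in a smaller closed ball, exists for all $s\ge0$, and converges to some $Q_*$. Finally $d\Phi/ds\le-\Phi/C_1^2$, so $\Phi(Q_*)=0$.
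\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Theorems \ref{T1} and \ref{T2}, the norm $\|V-T\|_{H^1}$ is bounded in terms of $\mathcal K$ and $N$, and $\alpha_V$ is a Blaschke product with $N$ zeros in $\mathcal K$. We can therefore choose $E$ and $\gamma$, independently of $V$, with $\|Q_V\|_2\le E-1$ and $|\alpha_V|\ge2\gamma$ on $\Gamma$. Take $\sigma_j^*=\sigma_j(Q_V)$. For $Q\in\cO$, write $D_Q$ for the function $D(\cdot;0)$. Then $Q_V^0=0$ and $D_{Q_V}=g_V$.

At $t=0$, Lemma \ref{frame} gives $\|g-g_V\|_\cA+\|Q-Q_V\|_2\lesssim\varepsilon$. If $\varepsilon_0$ is small, Lemma \ref{jost}(b) and (\ref{lip}) then give
\begin{equation}\label{init}
\|Q\|_2\le E-\tfrac12,\qquad \min_\Gamma|\alpha|\ge\tfrac32\gamma,\qquad
\Phi^{1/2}\lesssim\varepsilon,\qquad \|U^0-T\|_{H^1}\lesssim\varepsilon .
\end{equation}
For the last bound we used (\ref{gauge}) and
\[
g^0-I=D_Q^{-1}\big((g-g_V)+(D_{Q_V}-D_Q)\big).
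\]
By Rouch\'e's theorem, the numbers $N_j$ agree with those of $V$. By Lemma \ref{cons}, (\ref{tr1}) and (\ref{tr2}), the $N_j$ and all four quantities in (\ref{init}) are conserved.

Now fix any $t$, and let $Q$, $g$, $g^0$ refer to $U(t)$. By the first two bounds in (\ref{init}), $\cO$ contains a ball about $Q$ whose radius is independent of $t$, $U$ and $V$. For small $\varepsilon_0$, Proposition \ref{grad} gives $Q_*$ in this ball with $\Phi(Q_*)=0$ and $\|Q-Q_*\|_2\lesssim\varepsilon$.

By Theorem \ref{T2}, $Q_*$ is the potential of a multi-soliton $V^t$ with frame $D_{Q_*}$ and with no eigenvalues outside $\Omega$. It has the required $N_j$ and $\sigma_j$. Lemma \ref{frame} and the last bound in (\ref{init}) give $\|g^0-I\|_\cA\lesssim\varepsilon$. Since $g=D_Qg^0$,
\[
\|g-D_{Q_*}\|_\cA\le\|D_Q\|_\cA\|g^0-I\|_\cA+L\|Q-Q_*\|_2\lesssim\varepsilon .
\]
The theorem now follows from (\ref{equiv}).
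\end{proof}

The gauge equivalent Fordy--Kulish system \cite{FK} is
\begin{equation}\label{nls}
Q_t=[T,Q_{xx}]-\tfrac12[Q,[Q,[T,Q]]],\qquad Q\in\m .
\end{equation}
For projective spaces it is the focusing vector NLS equation, and for Grassmannians it is the focusing matrix NLS equation.

\begin{corollary}
Let $V$ be as in Theorem \ref{T3}. Let $Q\in C(\mathbb R;H^2)$ solve (\ref{nls}), with $\varepsilon=\|Q(0)-Q_V\|_2\le\varepsilon_0$. Then for every $t$ there is a multi-soliton $V^t$, with eigenvalues as in Theorem \ref{T3}, such that $\|Q(t)-Q_{V^t}\|_2\le C\varepsilon$.
\end{corollary}

\begin{proof}
Equation (\ref{nls}) conserves $\|Q\|_2$. It is the compatibility condition of (\ref{nlslax}) with $Q_2=[T,Q_x]+\frac12[Q,[T,Q]]$. The proof of Lemma \ref{cons}, with the factors $g$ omitted, shows that $\alpha$ is conserved. So the first three bounds in (\ref{init}) hold for all $t$. Now apply Proposition \ref{grad} and Theorem \ref{T2}.
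\end{proof}

The dynamics entered only through conserved quantities which are continuous in $H^1$ for (\ref{ghm}) and in $L^2$ for (\ref{nls}). Both results therefore extend to all limits of $H^2$ solutions in these norms.

\section{The explicit solutions}

Admissible data are easy to write down on every $M$. For any $W_k\in M$ and any $\mu_k\in\mathbb C^+$, equal or not, put
\begin{equation}
B_{\rm in}(z)=\prod_k\Big(\frac{z-\mu_k}{z-\bar\mu_k}\Big)^{iW_k-j_nI}.
\end{equation}
Each exponent is Hermitian with nonnegative integer eigenvalues, so the product is inner. For real $z$ each factor is a scalar multiple of an element of $G$, so the product is admissible. Lemma \ref{fact} supplies the spectral pair. This applies in particular to the exceptional spaces of $E_6$, with $n=27$, and of $E_7$, with $n=56$.

For the Grassmannian of $p$-planes, take $\g=\mathfrak{su}(n)$ and $J=\mathrm{diag}(I_p,0)-\frac pnI$. Let $K=1$ and $A=\mu=\xi+i\kappa=|\mu|e^{i\phi}$. Let $\Theta_0$ consist of unit vectors $\theta_1\in\mathbb C^p$ and $\theta_2\in\mathbb C^{n-p}$. With
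\[
u=\kappa(x-2\xi t),\qquad v=\xi x-(\xi^2-\kappa^2)t,
\]
formula (\ref{sol}) becomes $U=g^\dagger Tg$, where
\begin{equation}
g=I+(e^{2i\phi}-1)P,\qquad
P=\frac1{2\cosh u}\begin{pmatrix}e^{u}\theta_1\theta_1^\dagger&e^{-iv}\theta_1\theta_2^\dagger\\ e^{iv}\theta_2\theta_1^\dagger&e^{-u}\theta_2\theta_2^\dagger\end{pmatrix}.
\end{equation}
Here $|U_x|^2=2\kappa^2\sech^2u$ and $|U-T|^2=2\sin^2\phi\,\sech^2u$. The integrals are $4\kappa$ and $4\kappa/|\mu|^2$, in agreement with Theorem \ref{T2}. For $SU(2)$ and $\mu=(1-e^{i\vartheta})^{-1}$ with $0<\vartheta<\pi$, the third component of the unit spin is $1-(1+\cos\vartheta)\sech^2u$. This is the profile found in \cite{SH}.

Finally, for $SU(2)$ take a Jordan block:
\[
A=\begin{pmatrix}\mu&1\\0&\mu\end{pmatrix},\qquad
\Theta_0=\begin{pmatrix}1&0\\1&0\end{pmatrix}.
\]
The rows of $\Theta$ are $e^{\pm(u-iv)/2}\big(1,\ \mp\frac i2(x-2\mu t)\big)$. Equations (\ref{lyap}) and (\ref{tau}) give
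\begin{equation}
|U_x|^2=2\,\partial_x^2\log\big(\cosh^2u+u^2+4\kappa^4t^2\big).
\end{equation}
The integral is $8\kappa$, so $\mu$ is a double eigenvalue. Solutions of this type appear in \cite{DLS}. Theorem \ref{T3} applies to this one and to all two-solitons with eigenvalues near $\mu$, with the same constants.

\section{Concluding remarks}

We have shown that on every compact Hermitian symmetric space the quasideterminant (\ref{sol}) gives exactly the fields whose energy is carried by finitely many eigenvalues, and that these fields are uniformly stable in $H^1$. The proof rests on the Lipschitz bound (\ref{lip}) and the symmetry relations (\ref{key}). Neither of them distinguishes simple from multiple eigenvalues.

The stability is orbital: we do not assert that the fields $V^t$ belong to a single solution. At a multiple eigenvalue we fix the number and the sum of the nearby eigenvalues, but not their individual positions. Compactness of $G$ is used throughout, so the noncompact $GL(n)$ model is not covered. It would be interesting to carry the gradient inequality to the other Sobolev norms treated in \cite{KT,LS}, and to find how the constant $C$ depends on $N$.

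\end{document}
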